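\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bG}{\mathbb{G}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\bK}{\overline{K}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\sK}{{}^*\!K}
\newcommand{\sG}{{}^*\Gamma}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\dv}{div}

\title{Vojta's conjecture for Drinfeld modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

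\begin{document}

\begin{abstract}
Let $\phi$ be a Drinfeld module over a finite separable extension of $\Fq(t)$, and let $\Gamma$ be a finitely generated $\phi$-submodule of $\bG_a$. We prove Vojta's conjecture, with the counting function truncated at level one, for those rational points of an arbitrary smooth projective variety whose coordinates lie in $\Gamma$. We also prove an $abc$ theorem and a bound on greatest common divisors for the values of polynomials on $\Gamma^g$. In particular, Siegel's theorem for Drinfeld modules holds unconditionally.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Siegel's theorem \cite{Siegel} on integral points on curves, the theorems of Faltings \cite{Faltings} on abelian varieties, and the $abc$ conjecture all fit into a single inequality proposed by Vojta \cite{Vojta}. For a smooth projective variety $Y$ with a normal crossings divisor $\Delta$, it bounds the height of a point relative to $K_Y+\Delta$ by the primes at which the point meets $\Delta$, counted without multiplicity. In characteristic $p$ the inequality is false, as the points $t^{p^n}$ of $\mathbb{P}^1\setminus\{0,1,\infty\}$ show.

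Drinfeld modules of generic characteristic are expected to provide a setting in which such phenomena disappear. Denis \cite{Denis} conjectured a Mordell--Lang statement for them. Ghioca and Tucker \cite{findrin} conjectured that a finitely generated $\phi$-submodule $\Gamma$ contains only finitely many points that are $S$-integral with respect to a given point. They proved this in \cite{GT} under two hypotheses: that the ground field has one infinite place, and that an unproved lower bound for linear forms in logarithms holds at the finite places. Coccia and Ghioca \cite{CG} removed the first hypothesis, leaving the rest of the argument unchanged. In this paper we prove that Vojta's inequality itself holds, in every dimension and with truncation at level one, for points whose coordinates lie in $\Gamma$ (Theorem~\ref{Vojta}). We deduce it from an $abc$ theorem and a bound on greatest common divisors (Theorem~\ref{abc}). Siegel's theorem, free of both hypotheses, is a special case (Corollary~\ref{Siegel}). It says that $\gamma-\alpha$ has a zero outside $S$ for almost all $\gamma\in\Gamma$, whereas Theorem~\ref{abc} says that the simple zeros account for nearly the whole height of $\gamma-\alpha$.

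Several other diophantine statements are known for Drinfeld modules. Scanlon \cite{Scanlon} proved the Manin--Mumford conjecture, and Ghioca \cite{Ih} proved the analog of Ih's conjecture. Cases of Denis's Mordell--Lang conjecture were obtained in \cite{IMRN} and \cite{dynml}; our method also yields a statement of this kind (Corollary~\ref{ML}). The closest relatives of our results belong to Nevanlinna theory. They are the truncated second main theorems of Yamanoi \cite{Yam04,Yam15} and Noguchi--Winkelmann--Yamanoi \cite{NWY} for holomorphic curves in semiabelian varieties and their covers. Bounds on greatest common divisors go back to Bugeaud--Corvaja--Zannier \cite{BCZ}. For recent work on abelian varieties over function fields see \cite{Gao}, and for an announced proof of Vojta's conjecture over number fields see \cite{OpenAI}; neither is used here.

We use no linear forms in logarithms. Instead we divide a point of $\Gamma^g$ by $\phi_{t^n}$, as Siegel did, and construct auxiliary polynomials in the derivatives of the quotient. Auxiliary differential polynomials were used in characteristic $p$ by Osgood \cite{Osgood} and Voloch \cite{Voloch}, and the way we count common zeros is adapted from \cite{Yam04}. The main difficulty is to show that these polynomials do not vanish, that is, that the points of $\Gamma^g$ satisfy no unexpected differential equation (Theorem~\ref{differential}). We prove this near a pole of the point. There the $\infty$-adic Galois representation of Yu \cite{Yu}, whose image was determined by Zywina \cite{Zywina}, moves the point by a small multiple of itself. An argument of Kaplansky \cite{Kaplansky} then turns any equation into an additive one.

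Section~\ref{notation} contains the definitions and the statements of our results. They are proved in Section~\ref{proof}.

\section{Notation}\label{notation}

\subsection{Drinfeld modules}
Let $q$ be a power of a prime $p$, let $A=\Fq[t]$, and let $K$ be a finite extension of $\Fq(t)$. \emph{Except in Corollary~\ref{Siegel}, we assume that $K/\Fq(t)$ is separable.} Let $\tau$ be the $q$-power Frobenius, and let $\phi:A\to K\{\tau\}$ be a Drinfeld module of generic characteristic and rank $d\ge1$. Thus $\phi_t=t+a_1\tau+\dots+a_d\tau^d$ with $a_d\neq0$. We let $\phi$ act diagonally on $\bG_a^g$. An \emph{algebraic $\phi$-submodule} is an algebraic subgroup stable under this action. Throughout, $\Gamma$ is a finitely generated $\phi$-submodule of $\bG_a(K)$. Every finitely generated $\phi$-submodule of $\bG_a^g(K)$ is contained in $\Gamma^g$ for some such $\Gamma$.

Let $E$ be the ring of endomorphisms of $\phi$ over $\bK$. It is a commutative domain, finite over $A$. Its elements are defined over a finite separable extension of $K$, and no new endomorphisms appear over larger fields (see \cite[Section 4.7]{Goss}). For $\pi\in E^g$ we put $\pi(X)=\sum_i\pi_i(X_i)$. A \emph{special hypersurface} of $\bG_a^g$ is one of the form $\pi(X)=c$ with $\pi\ne0$ and $c\in\bK$. For $g=1$ it is a finite set.

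\subsection{Valuations and heights}
For a place $v$ of $K$, let $\deg v$ be the degree of its residue field over $\Fp$, and put $\log|x|_v=-\ord_v(x)\deg v$. The absolute value of a vector is the maximum of those of its coordinates, and its height is $h(x)=\sum_v\log^+|x|_v$. For a finite set of places $S$ and for $x,y\in K^*$, put
\[
N_S^{(1)}(x)=\sum_{\substack{v\notin S\\ \ord_v x>0}}\deg v,\qquad
h_{\gcd}(x,y)=\sum_v\min\left(\log^+|x|_v^{-1},\log^+|y|_v^{-1}\right).
\]
If $\Delta$ is an effective divisor on a projective variety and $P\notin\Delta$ is a rational point, then $N_S^{(1)}(\Delta,P)$ is the sum of $\deg v$ over the places $v\notin S$ at which $P$ meets $\Delta$ on a fixed model. Changing $S$ or the model changes these counting functions by a bounded amount.

\subsection{Hasse derivatives}
Let $D^j$ ($j\ge0$) be the Hasse derivatives on $K^{\rm sep}$ with respect to $t$. The map $x\mapsto\sum_jD^j(x)z^j$ is a ring homomorphism which sends $t$ to $t+z$ and commutes with the Galois action, and $D^iD^j=\binom{i+j}{i}D^{i+j}$. If $Q$ is a power of $p$ and $j<Q$, then $D^j$ is linear over the $Q$-th powers. For a vector $x$ we write $J^rx=(D^jx)_{0\le j\le r}$.

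\begin{fact}\label{Hasse}
Let $K'/K$ be a finite separable extension and let $w$ be a place of $K'$.
\begin{enumerate}
\item[(a)] There are constants $C_{j,w}$ with $|D^jx|_w\le C_{j,w}|x|_w$ for all $x\in K'$.
\item[(b)] Suppose $w$ is finite and unramified over $\Fq(t)$, and $x$ is integral at $w$. Then all $D^jx$ are integral at $w$, and $\ord_wx$ is the least $j$ for which $D^jx$ is a unit. In particular $\ord_wD^jx\ge\ord_wx-j$.
\item[(c)] If $c_1,\dots,c_s\in K'$ are linearly independent over the constant field of $K'$, then $\det(D^{j_\mu}c_\nu)\neq0$ for some $j_1,\dots,j_s$.
\item[(d)] The set $J^r(K^g)$ is Zariski dense in $\bA^{g(r+1)}$.
\end{enumerate}
\end{fact}

These statements are standard. For (a), take $Q>j$ and write $x=\sum_{i<Q}\varpi^iu_i^Q$ with $\varpi$ a uniformizer; the terms have distinct valuations. For (b) and (c), use the Taylor expansion at an unramified place. For (d), write $x=\sum_{i<Q}t^iu_i^Q$ with $Q>r$.

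Let $R=K[X_i^{(j)}:1\le i\le g,\ j\ge0]$, with $X_i^{(0)}=X_i$, and let $R_r$ be the subring generated by the variables of order $j\le r$. For $F\in R_r$ we write $F[x]=F(J^rx)$. The $D^j$ act on $R$ in such a way that $(D^jF)[x]=D^j(F[x])$.

\subsection{Statement of the results}
Our main result is the following.

\begin{theorem}\label{Vojta}
Let $Y$ be a smooth projective geometrically irreducible variety of dimension $g$ over $K$. Let $\Delta$ be a simple normal crossings divisor and $B$ an ample divisor on $Y$, and let $f_1,\dots,f_g\in K(Y)$ be algebraically independent over $K$. For every $\epsilon>0$ and every finite set of places $S$, there is a proper closed subset $W\subset Y$ such that
\[
h_{K_Y+\Delta}(P)\le N_S^{(1)}(\Delta,P)+\epsilon\, h_B(P)
\]
for all $P\in Y(K)\setminus W$ with $f_1(P),\dots,f_g(P)\in\Gamma$.
\end{theorem}

In particular, if $Y$ is of general type then these points are not Zariski dense. On $\bG_a^g$ itself we obtain sharper inequalities and a description of the exceptional set.

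\begin{theorem}\label{abc}
Let $F,G\in K[X_1,\dots,X_g]$ be nonzero, let $S$ be a finite set of places, and let $\epsilon>0$. There is a finite union $W$ of special hypersurfaces such that for all $\gamma\in\Gamma^g\setminus W$ we have $F(\gamma)G(\gamma)\ne0$, and the following hold.
\begin{enumerate}
\item[(i)] If $F$ is squarefree, then $N_S^{(1)}(F(\gamma))\ge h(F(\gamma))-\epsilon h(\gamma)$.
\item[(ii)] If $F$ and $G$ are coprime, then $h_{\gcd}(F(\gamma),G(\gamma))\le\epsilon h(\gamma)$.
\item[(iii)] If $F$ is not invariant under translation by any algebraic $\phi$-submodule of positive dimension, then $h(F(\gamma))\ge c\,h(\gamma)$, where $c>0$ depends only on $\phi$, $\Gamma$ and $F$.
\end{enumerate}
\end{theorem}

Parts (i) and (iii) together contain the analog of Faltings's theorem on integral points in the complement of an ample divisor. By (i), if $F\in K[X]$ is squarefree and nonconstant, then $F(\gamma)$ is a perfect power for only finitely many $\gamma\in\Gamma$. By (ii), if $\beta_1,\beta_2\in K$ are linearly independent over $E$, then $h_{\gcd}(\phi_a(\beta_1),\phi_a(\beta_2))=o(q^{d\deg a})$ as $\deg a\to\infty$. Both theorems rest on the next one.

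\begin{theorem}\label{differential}
Let $F\in R$ be nonzero. Then the solutions $\gamma\in\Gamma^g$ of the differential equation $F[\gamma]=0$ lie in a finite union of special hypersurfaces.
\end{theorem}

\begin{cor}\label{ML}
Let $V\subset\bG_a^g$ be a subvariety. Then the Zariski closure of $V\cap\Gamma^g$ is a finite union of translates of algebraic $\phi$-submodules.
\end{cor}

As in \cite{GT}, a point $\gamma\in K$ is \emph{$S$-integral with respect to} $\alpha\in K$ if $\gamma$ and $\alpha$ have distinct reductions in $\mathbb{P}^1$ at every place outside $S$.

\begin{cor}\label{Siegel}
Let $K$ be any finite extension of $\Fq(t)$, separable or not. For every $\alpha\in K$ and every finite set of places $S$, only finitely many $\gamma\in\Gamma$ are $S$-integral with respect to $\alpha$.
\end{cor}

\begin{remark}
Separability cannot be dropped from Theorem~\ref{abc}(i). If $K=\Fq(t^{1/p})$ and both $\phi$ and $\Gamma$ are defined over $\Fq(t)$, then every element of $\Gamma$ is a $p$-th power in $K$. We also note that our proofs are not effective, and that we do not treat products of distinct Drinfeld modules.
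\end{remark}

\section{Proofs of our main results}\label{proof}

We may replace $K$ by a finite separable extension and enlarge $\Gamma$ and $S$. We may also restrict $\phi$ to $\Fp[t]$. This does not change $E$, since the endomorphism ring of the restriction is commutative and contains $\phi(A)$. So we assume that $q=p$, that $E$ is defined over $K$, and that $\Gamma$ is stable under $E$. We assume that $S$ contains the infinite places, the places ramified over $\Fp(t)$, the places of bad reduction, and the poles of a set of generators of $\Gamma$. Then $\Gamma$ lies in the ring $\cO_S$ of $S$-integers.

We argue with sequences of points. To avoid passing to subsequences, we fix a nonprincipal ultrafilter on $\mathbb{N}$ and write $\sK$, $\sG$, and so on, for the ultrapowers. Heights, valuations and sums over places are computed termwise. Inequalities, limits and the symbols $O$ and $o$ are understood along the ultrafilter. A named place or polynomial is always a fixed one.

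Call $\gamma\in\sG^g$ \emph{generic} if $\pi(\gamma)\notin\bK$ for all nonzero $\pi\in E^g$. There are only countably many special hypersurfaces. Hence a subset of $\Gamma^g$ which does not lie in finitely many of them contains a sequence defining a generic point. Let $\gamma$ be generic and put $H=h(\gamma)$. Then $H\to\infty$, because $K$ has only finitely many elements of bounded height.

Since $\Gamma/\phi_t(\Gamma)$ is finite, we can choose $\delta_0=\gamma$ and $\delta_n\in\sG^g$ with $\delta_n-\phi_t(\delta_{n+1})\in\Gamma^g$ for all $n\in\mathbb{N}$. We call the $\delta_n$ the \emph{division points} of $\gamma$. Thus
\[
\gamma=\phi_{t^n}(\delta_n)+c_n,\qquad c_n\in\Gamma^g.
\]
Put $N=p^{dn}$. At every place $\log^+|\delta_n|_v=N^{-1}\log^+|\gamma|_v+O(1)$. By Fact~\ref{Hasse}(a) and (b), every $P\in R$ therefore satisfies
\begin{equation}\label{height}
h(P[\delta_n])\le \deg(P)\,H/N+O(1).
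\end{equation}
Put $U_i^{(j)}=D^j(\phi_{t^n}(X_i)+c_{n,i})\in R$, so that $U_i^{(j)}[\delta_n]=D^j\gamma_i$. These polynomials have degree at most $N$. For $j\ge1$ we have
\begin{equation}\label{triangular}
U_i^{(j)}=t^nX_i^{(j)}+G_{i,j}(X_i)+\sum_{1\le l<j,\ lp^b\le j}\lambda_{j,l,b}\bigl(X_i^{(l)}\bigr)^{p^b},
\end{equation}
with $\deg G_{i,j}\le N$ and $\lambda_{j,l,b}\in K$. In particular $R_r$ is finite over the subring generated by the $U_i^{(j)}$ with $j\le r$.

Call $\gamma$ \emph{free} if $F[\gamma]\neq0$ for every nonzero $F\in R$. Comparing transcendence degrees, we see that the division points of a free point are free. We first prove two global estimates for free points. Afterwards we show that every generic point is free.

\begin{lemma}\label{codim}
Let $F\in R$ be nonzero. Then the codimension of the ideal $I_k=(F,D^1F,\dots,D^kF)$ tends to infinity with $k$. (The unit ideal has infinite codimension.)
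\end{lemma}

\begin{proof}
We work over $\bK$. If the lemma fails, the codimension is eventually a constant $c$. For large $k$, the primes of codimension $c$ containing $I_k$ form a decreasing sequence of nonempty finite sets. So one prime contains all the $I_k$, and it is generated by polynomials of order at most some $r$.

Identify a point $(x^{(j)})_{j\ge0}$ with the series $x(z)=\sum_jx^{(j)}z^j\in\bK[[z]]^g$. Then $\sum_k(D^kF)(x)z^k=\widetilde F[x(z)]$. Here $\widetilde F\ne0$ is obtained by applying $c\mapsto\sum_jD^j(c)z^j$ to the coefficients of $F$, and derivatives are taken with respect to $z$. We have found a series $x(z)$ such that $\widetilde F$ vanishes on all series congruent to $x(z)$ modulo $z^{r+1}$.

Let $Q$ be a power of $p$ larger than $r$ and than the order of $F$. Consider the series $x(z)+\sum_{i<Q}z^iu_i$ with $u_i\in z^Q\bK[[z^Q]]^g$. Their derivatives of order less than $Q$ depend on $(u_i)$ through an invertible affine map, so they form a Zariski dense set over $\bK((z))$. Hence $\widetilde F=0$, a contradiction.
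\end{proof}

\begin{proposition}\label{Thue}
Let $\gamma$ be generic and free, and let $F\in R$ be nonzero.
\begin{enumerate}
\item[(a)] If $\log^+|\gamma|_v=o(H)$, then $\log|F[\gamma]|_v\ge-o(H)$.
\item[(b)] There is an integer $k$ with $\sum_{v\notin S}\max(\ord_vF[\gamma]-k,0)\deg v=o(H)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{codim}, choose $k$ such that $I_k$ has codimension at least $g+1$. Choose $r\ge1$ such that its generators lie in $R_r$, and put $m=g(r+1)$. The constants $C_1,C_2$ below do not depend on $n$.

By \eqref{triangular}, $R_r$ is the polynomial ring in the $X_i$ and the $U_i^{(j)}$ with $1\le j\le r$. Give the former weight $1/N$ and the latter weight $1$. Induction on $j$ shows that $X_i^{(j)}$ has weight at most $j$ for $j\ge1$. Now divide repeatedly by the $U_i^{(0)}$, which are polynomials of degree $N$ in $X_i$. We find that every element of $R_r$ of degree at most $s$ has the form
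\[
\sum_{0\le\beta_1,\dots,\beta_g<N}X^\beta G_\beta(U),\qquad \deg G_\beta\le rs.
\]
Consequently these elements span a space of dimension at most $C_1N^gs^{m-g-1}$ modulo the ideal generated by the $(D^jF)(U)$, $j\le k$. In $R_r$ they form a space of dimension at least $s^m/m!$. So there is a nonzero polynomial
\[
P=\sum_{j\le k}B_j\cdot(D^jF)(U),\qquad B_j\in R_r,\qquad \deg P\le C_2N^{g/(g+1)}.
\]
By freeness and \eqref{height},
\begin{equation}\label{aux}
0\ne P[\delta_n]=\sum_{j\le k}B_j[\delta_n]\,D^j(F[\gamma]),\qquad h(P[\delta_n])\le C_2N^{-\frac1{g+1}}H+O(1).
\end{equation}

In case (a) we have $\log^+|B_j[\delta_n]|_v=o(H)$. By Fact~\ref{Hasse}(a),
\[
\log|F[\gamma]|_v\ge\log|P[\delta_n]|_v-o(H)\ge-h(P[\delta_n])-o(H).
\]
Letting $n\to\infty$ proves (a).

For (b), Fact~\ref{Hasse}(b) gives $\ord_vP[\delta_n]\ge\ord_vF[\gamma]-k$ outside a finite set of places that depends only on $F$ and the $B_j$. The places of this set not in $S$ contribute $o(H)$, by (a). So the sum in (b) is at most $h(P[\delta_n])+o(H)$, and we again let $n\to\infty$.
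\end{proof}

\begin{proposition}\label{common}
Let $\gamma$ be generic and free, and let $F,G\in R$ be coprime. Let $\Sigma$ be the set of places outside $S$ at which both $F[\gamma]$ and $G[\gamma]$ vanish. Then $\sum_{v\in\Sigma}\deg v=o(H)$.
\end{proposition}

\begin{proof}
Say $F,G\in R_r$ with $r\ge1$, both of degree at most $e$, where $e\ge1$. Put $m=g(r+1)$. The polynomials $F(U)$ and $G(U)$ have degree at most $eN$. They are coprime, since $R_r$ is finite over the ring generated by the $U_i^{(j)}$. Let $\mathfrak a$ be the ideal they generate in $R$.

Fix a power $Q>r$ of $p$. Let $V_{s,w}\subset R_{Q-1}$ be the space of polynomials of degree at most $s$ in the $m$ variables of order at most $r$, and of degree at most $w$ in the $m'$ remaining variables. For $j<Q$ we have $D^jV_{s,w}\subset V_{s,w+Q}$. Indeed, $D^j$ differentiates at most $j$ factors of a monomial, and $\binom{j+l}{j}\equiv0\pmod p$ when $j,l<Q\le j+l$.

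Fix $w$, independent of $n$, with $\binom{w+Q+m'}{m'}\le2\binom{w+m'}{m'}$. By the formula for the Hilbert series of a complete intersection, the image of $V_{s,w+Q}$ in $R/\mathfrak a$ has dimension at most
\[
(eN)^2\binom{s+m-2}{m-2}\binom{w+Q+m'}{m'}\le2\left(\frac{emN}{s}\right)^2\dim V_{s,w}.
\]
For $s=\lceil2emN\sqrt Q\rceil$ this is less than $Q^{-1}\dim V_{s,w}$. By the Leibniz rule, $P\mapsto D^jP\bmod\mathfrak a$ is $K$-linear on the subspace where $D^iP\in\mathfrak a$ for all $i<j$. Imposing these conditions successively, we find a nonzero $P\in V_{s,w}$ with $D^jP\in\mathfrak a$ for all $j<Q$.

Apart from a fixed finite set of places, every $v\in\Sigma$ is then a zero of $D^j(P[\delta_n])$ for all $j<Q$. So $\ord_vP[\delta_n]\ge Q$ by Fact~\ref{Hasse}(b). As $P[\delta_n]\neq0$, inequality \eqref{height} gives
\[
Q\sum_{v\in\Sigma}\deg v\le(s+w)H/N+O(1).
\]
Letting $n\to\infty$ we get $\lim H^{-1}\sum_{v\in\Sigma}\deg v\le2em/\sqrt Q$, and $Q$ is arbitrary.
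\end{proof}

We turn to the proof that generic points are free. It needs one deep result. In the skew field $\bK((\tau^{-1}))$ there is a series $\Theta=\sum_{i\ge0}\kappa_i\tau^{-i}$, with $\kappa_i\in K^{\rm sep}$ and $\kappa_0\ne0$, such that $\phi_t\Theta=\Theta\tau^d$ (see \cite[Section 2]{Zywina}). The $\infty$-adic representation of the Weil group of $K$ is $\rho_\infty(\sigma)=\sigma(\Theta)\tau^{\deg\sigma}\Theta^{-1}$. Let $B_\phi$ be the centralizer of $E$ in $\bK((\tau^{-1}))$. Theorem 1.2 of \cite{Zywina} states that the image of $\rho_\infty$ meets $B_\phi^\times$ in an open subgroup of finite index. The elements $1+\phi_t^{-m}$ of $B_\phi^\times$ have valuation zero and tend to $1$, so we obtain the following.

\begin{fact}\label{Zywina}
For every sufficiently large $m$ there is $\sigma\in\Gal(K^{\rm sep}/K\overline{\mathbb{F}}_p)$ with $\sigma(\Theta)=(1+\phi_t^{-m})\Theta$.
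\end{fact}

We also need an algebraic lemma. Let $\bk\supset\bK$ be an algebraically closed field. Let $\cM$ be the left $\bk\{\tau\}$-module of additive polynomials over $\bk$ in the $X_i^{(j)}$ with $j\le r$. Let $T$ be the endomorphism of $\cM$ which substitutes $D^j(\phi_t(X_i))$ for $X_i^{(j)}$. A submodule is \emph{saturated} if the quotient by it has no $\bk\{\tau\}$-torsion.

\begin{lemma}\label{linear}
Every nonzero saturated $T$-stable submodule $\cI\subset\cM$ contains $\pi(X)$ for some nonzero $\pi\in E^g$.
\end{lemma}

\begin{proof}
Let $\cM_0\subset\cM$ consist of the polynomials in the variables of order $0$. The polynomial $(T-t^{p^s})(X_i^{(j)})^{p^s}$ involves only variables of order less than $j$ when $j\geq1$. Hence $\cM/\cM_0$ is a torsion $\bk[T]$-module. Moreover, the only eigenvalue of $T$ on $\tau^s\cM/\tau^{s+1}\cM$ is $t^{p^s}$.

Since $\cI$ is saturated, it contains an element with nonzero linear part. On linear parts, $T-t$ sends $X_i^{(j)}$ to $X_i^{(j-1)}$ and kills $X_i$. So some $\ell\in\cI$ has linear part $\sum_ic_iX_i\neq0$.

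Suppose that $\cI\cap\cM_0=0$. Then $\ell$ is $\bk[T]$-torsion. Replacing $\ell$ by its component in the generalized $t$-eigenspace does not change its linear part. Let $\log_\phi=1+\cdots\in K\{\{\tau\}\}$ be the formal logarithm, so that $\log_\phi\circ\,\phi_t=t\log_\phi$. The additive power series $\ell-\sum_ic_i\log_\phi(X_i)$ has no linear part and is killed by a power of $T-t$. It is therefore zero, because $t^{p^s}\ne t$ for $s\ge1$. So $\log_\phi$ is a polynomial, which contradicts $\log_\phi\circ\,\phi_t=t\log_\phi$ on comparing degrees.

Thus $\cI\cap\cM_0\neq0$. Choose in it a nonzero $T$-stable submodule of minimal rank; we may take it saturated. Some coordinate projection to $\bk\{\tau\}$ is nonzero on this submodule, and is then injective by minimality. So the submodule is generated by one element $\sum_j\alpha_j(X_j)$, and by saturation some $\alpha_i$ is separable. Stability under $T$ gives $\psi\in\bk\{\tau\}$ with $\alpha_j\phi_t=\psi\alpha_j$ for all $j$. The kernel of $\alpha_i$ is a finite $\phi$-submodule, so $\phi_a=\beta\alpha_i$ for some nonzero $a\in A$ and some $\beta$. Then $\beta\psi\alpha_i=\phi_a\phi_t=\phi_t\beta\alpha_i$, whence $\beta\psi=\phi_t\beta$. Hence every $\beta\alpha_j$ commutes with $\phi_t$, and we take $\pi=(\beta\alpha_j)_j$.
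\end{proof}

Now fix a place $v$ and extend it to $\bK$. The elements $z\in{}^*\bK$ with $\log^+|z|_v=O(H)$ form a valuation ring. On this ring put
\[
\|z\|=\exp\left(\lim H^{-1}\log|z|_v\right).
\]
The elements with $\|z\|=0$ form the maximal ideal. The quotient $L$ is an algebraically closed field with a nonarchimedean absolute value $\|\cdot\|$, which is trivial on $\bK$. Let $\bk\supset\bK$ be its residue field. By Fact~\ref{Hasse}(a), for every finite separable extension $K'/K$ and every $z\in\sK'$ in our ring, we have
\begin{equation}\label{bounded}
\|D^jz\|\le\|z\|.
\end{equation}
We write $\partial^\alpha$ for the partial Hasse derivatives of a polynomial with respect to its variables, so that $P(\xi+Z)=\sum_\alpha\partial^\alpha P(\xi)Z^\alpha$. The next lemma is the heart of the paper.

\begin{lemma}\label{local}
Let $x\in\sG^{g_1}$ and $y\in\sG^{g_2}$ have height $O(H)$, where $g_1\ge1$ and $g_1+g_2=g$. Assume that
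\begin{enumerate}
\item[1.] $\|\pi(x)\|>1$ for every nonzero $\pi\in E^{g_1}$;
\item[2.] $\|G[y]\|=1$ for every nonzero differential polynomial $G$ over $K$ in $g_2$ unknowns.
\end{enumerate}
Then for every nonzero $F\in R_r$ and every $\alpha$ we have $\|\partial^\alpha F[x,y]\|\le\|F[x,y]\|$. The inequality is strict if $\alpha$ involves one of the variables corresponding to $x$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the ring of all $G[y]$. By condition 2 it is a polynomial ring over $K$ on which $\|\cdot\|$ is trivial. Taking norms, we see that condition 2 also holds for $G$ with coefficients in a finite Galois extension of $K$. We view $F$ as an element of $\Lambda[Z]$, where $Z$ denotes the variables corresponding to $J^rx$. Let $x_n$ be the division points of $x$, and put $\xi=J^rx$ and $\xi_n=J^rx_n$. Then
\[
\|\xi_n\|=\|x_n\|=\|x\|^{p^{-dn}}>1,
\]
and these numbers tend to $1$.

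\smallskip
\noindent{\bf\emph{Step 1.}} \emph{Let $P\in\Lambda[Z]$, let $m$ be as in Fact~\ref{Zywina}, and let $\rho>1$. Then there are vectors $\xi',\xi''$ over $L$ with}
\begin{equation}\label{symmetry}
\|\xi'-\xi\|\le\rho,\qquad\|\xi''-\xi-\xi_m\|\le\rho,\qquad\|P(\xi')\|=\|P(\xi'')\|.
\end{equation}
\emph{Moreover $\|\widetilde P(\xi')\|\le\|P(\xi')\|$ whenever $\widetilde P$ is a partial Hasse derivative of $P$ in the variables corresponding to $y$.}

Let $\sigma$ be given by Fact~\ref{Zywina}. Choose $l$ with $\|x\|^{p^{-l-1}}\le\rho$. Let $K'$ be a finite Galois extension of $K$ containing $\kappa_0,\dots,\kappa_l$, and let $\mathbb{F}$ be its constant field. Let $B_0,\dots,B_l$ be vectors of $g_1$ indeterminates, and write
\begin{equation}\label{expand}
P\Bigl(\Bigl(\sum_{i\le l}D^j(\kappa_i)B_i\Bigr)_{j\le r}\Bigr)=\sum_\nu c_\nu[y]\,P_\nu(B).
\end{equation}
Here $P_\nu\in\mathbb{F}[B]$, and the $c_\nu$ are differential polynomials over $K'$ which are linearly independent over $\mathbb{F}$.

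As $\mathbb{F}$ is finite, Fact~\ref{Hasse}(d) gives a point of $K^{g_2}$ at which the values of the $c_\nu$ are still independent over $\mathbb{F}$. By Fact~\ref{Hasse}(c), some determinant $\det(D^{j_\mu}c_\nu)$ is then a nonzero differential polynomial. Its value at $y$ has absolute value $1$. Let $Q$ be a power of $p$ larger than $r$ and all $j_\mu$. If the $u_\nu$ are $Q$-th powers in $\sK'$, then $D^{j_\mu}(\sum_\nu c_\nu[y]u_\nu)=\sum_\nu(D^{j_\mu}c_\nu)[y]u_\nu$. Cramer's rule and \eqref{bounded} give the first of the equalities
\begin{equation}\label{disjoint}
\Bigl\|\sum_\nu c_\nu[y]u_\nu\Bigr\|=\max_\nu\|u_\nu\|=\Bigl\|\sum_\nu\sigma(c_\nu)[y]u_\nu\Bigr\|.
\end{equation}
The second follows in the same way, with $\sigma$ acting on the coefficients.

Write $\Theta^{-1}=\sum_i\kappa_i'\tau^{-i}$. The coefficients $\kappa_0',\dots,\kappa_l'$ are purely inseparable over $K'$. Take $n$ large and put, coordinate by coordinate,
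\[
b=\sum_{i\le l}(\kappa_i')^{p^{dn}}x_n^{p^{dn-i}},\qquad b_i=b^{p^{-i}}\quad(0\le i\le l).
\]
For large $n$ all coordinates of the $b_i$ are $Q$-th powers in $\sK'$. Set
\[
x'=\sum_{i\le l}\kappa_ib_i,\qquad x''=\sum_{i\le l}\sigma(\kappa_i)b_i.
\]
These are the values at $x_n$ of two additive polynomials over $\bK$. Up to terms of degree at most $p^{dn-l-1}$, the two polynomials are
\[
\Theta\tau^{dn}\Theta^{-1}=\phi_{t^n}\quad\text{and}\quad\sigma(\Theta)\tau^{dn}\Theta^{-1}=\phi_{t^n}+\phi_{t^{n-m}}.
\]
Therefore $\|x'-x\|\le\rho$ and $\|x''-x-x_m\|\le\rho$. By \eqref{bounded}, the vectors $\xi'=J^rx'$ and $\xi''=J^rx''$ satisfy the two inequalities in \eqref{symmetry}.

Since $Q>r$, we have $D^jx'=\sum_iD^j(\kappa_i)b_i$ for $j\le r$, and similarly for $x''$. Put $u_\nu=P_\nu(b_0,\dots,b_l)$; these are $Q$-th powers. The automorphism $\sigma$ fixes the coefficients of $P$ and of the $P_\nu$. So \eqref{expand} gives $P(\xi')=\sum_\nu c_\nu[y]u_\nu$ and $P(\xi'')=\sum_\nu\sigma(c_\nu)[y]u_\nu$, and \eqref{disjoint} completes the proof of \eqref{symmetry}. Finally, $\widetilde P(\xi')=\sum_\nu\widetilde c_\nu[y]u_\nu$, where $\widetilde c_\nu$ is the corresponding derivative of $c_\nu$. This has absolute value at most $\max_\nu\|u_\nu\|=\|P(\xi')\|$.

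\smallskip
\noindent{\bf\emph{Step 2.}} Call $P\in\Lambda[Z]$ \emph{stable} if $\|\partial^\alpha P(\xi)\|<\|P(\xi)\|$ for all $\alpha\ne0$, the derivatives being taken with respect to $Z$. \emph{Suppose some nonzero $P$ is not stable. Then there is an additive polynomial $\ell$ over $L$, whose largest coefficient has absolute value $1$, such that $\|\ell(\xi_m)\|\le1$ for all large $m$.}

Take such a $P$ of minimal degree; it is not constant. Let $\mu$ be an element of largest absolute value among the $\partial^\alpha P(\xi)$ with $\alpha\neq0$. Then $\|\mu\|\ge\|P(\xi)\|$. Also $\|\mu\|\ge1$, because some $\partial^\alpha P$ is a nonzero element of $\Lambda$.

If $\alpha\ne0$ and the monomial $Z^\alpha$ is not additive, there is $\beta\ne0,\alpha$ with $\binom\alpha\beta\not\equiv0\pmod p$. Now $\binom\alpha\beta\partial^\alpha P=\partial^{\alpha-\beta}\partial^\beta P$, and $\partial^\beta P$ is zero or stable. Hence $\|\partial^\alpha P(\xi)\|<\|\mu\|$. Let $\ell(Z)$ be the sum of the additive terms of $\mu^{-1}P(\xi+Z)$. Its largest coefficient has absolute value $1$, and the other nonconstant terms have coefficients of absolute value less than $1$. So there is $\rho_0>1$ such that
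\[
\|\mu^{-1}P(\xi+z)-\ell(z)\|\le1\quad\text{whenever }\|z\|\le\rho_0.
\]
Take $m$ large enough that Fact~\ref{Zywina} applies and $\|\xi_m\|\le\rho_0$. Apply Step 1 with $1<\rho\le\rho_0$. We obtain
\[
\|\mu^{-1}P(\xi'')\|=\|\mu^{-1}P(\xi')\|\le\rho^{\deg P}.
\]
Thus $\|\ell(\xi''-\xi)\|\le\rho^{\deg P}$, and by additivity $\|\ell(\xi_m)\|\le\rho^{\deg P}$. Now let $\rho\to1$.

\smallskip
\noindent{\bf\emph{Step 3.}} \emph{Every nonzero $P\in\Lambda[Z]$ is stable.}

Consider the additive polynomials $\ell$, with coefficients of absolute value at most $1$, such that $\|\ell(\xi_m)\|\le1$ for all large $m$. Since $\|\xi_m\|\to1$, this condition depends only on the reduction of $\ell$ over $\bk$. The reductions form a submodule $\cI$ of $\cM$ (with $g_1$ in place of $g$).

The submodule $\cI$ is saturated. Indeed, if $\psi\in L\{\tau\}$ has integral coefficients and unit leading coefficient, then $\|\psi(z)\|\le1$ implies $\|z\|\le1$. It is stable under $T$, because $J^r(\phi_t(x_{m+1}))-\xi_m$ has coordinates in $K$.

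If some nonzero $P$ is not stable, then $\cI\neq0$ by Step 2. Lemma~\ref{linear} then gives a nonzero $\pi\in E^{g_1}$ with $\|\pi(x_m)\|\le1$ for large $m$. This implies $\|\pi(x)\|\le1$, contrary to condition 1.

\smallskip
To finish, let $\widetilde F$ be a nonzero partial Hasse derivative of $F$ in the variables corresponding to $y$. Both $F$ and $\widetilde F$ are stable, so their absolute values are constant on some ball of radius $\rho>1$ about $\xi$. The last assertion of Step 1 gives $\|\widetilde F(\xi)\|\le\|F(\xi)\|$. Together with the stability of $\widetilde F$, this proves the lemma.
\end{proof}

\begin{proposition}\label{key}
Let $\gamma\in\sG^g$ be generic, and let $v$ be any place.
\begin{enumerate}
\item[(a)] For every nonzero $F\in R_r$ and every $z\in L^{g(r+1)}$ with $\|z\|<1$, we have $\|F(J^r\gamma+z)\|\ge1$. In particular $\gamma$ is free, and $\log|F[\gamma]|_v\ge-o(H)$.
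\item[(b)] If $\|\gamma\|>1$ and $F\in R_0$ is as in Theorem~\ref{abc}\,{\rm(iii)}, then $\|F(\gamma)\|>1$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $g$.

\smallskip
\noindent{\bf\emph{Case 1.}} $\|\gamma\|>1$. The $\pi\in E^g$ with $\|\pi(\gamma)\|\le1$ form an $E$-submodule, of rank $g_2<g$. Choose a $g\times g$ matrix $\Pi$ over $E$, with nonzero determinant, whose last $g_2$ rows lie in this submodule. There are a matrix $\Pi'$ over $E$ and a nonzero $a\in A$ with $\Pi\Pi'=\Pi'\Pi=\phi_a$. Write $\gamma=\phi_a(\delta)+c$ with $\delta\in\sG^g$ and $c\in\Gamma^g$. Put $\Pi\delta=(x,y)$, where $y$ consists of the last $g_2$ coordinates. Then
\[
\gamma=\Pi'(x,y)+c,\qquad \phi_a(x,y)=\Pi\gamma-\Pi c.
\]
The second equality shows that $x$ satisfies condition 1 of Lemma~\ref{local}, that $\|y\|\le1$, and that $y$ is generic of height $O(H)$ (if $g_2>0$). By induction, $\log|G[y]|_v\ge-o(h(y))$ for every nonzero $G$. With \eqref{bounded}, this gives condition 2.

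The matrix $\Pi'$ induces an additive endomorphism $\Psi$ of $\bG_a^{g(r+1)}$, defined over $K$, with $J^r\circ\Pi'=\Psi\circ J^r$. Its kernel lies in that of the map induced by $\phi_a$, which is finite by the triangular shape of that map (compare \eqref{triangular}). So $\Psi$ is finite and surjective. Hence $z=\Psi(z')$ for some $z'$ with $\|z'\|\le1$. The reduction of $z'$ lies in $\ker\Psi$, whose points are defined over $\bK$. Subtracting such a point, we may assume that $\|z'\|<1$.

Apply Lemma~\ref{local} to the nonzero polynomial $F_1=F(\Psi(\cdot)+J^rc)$. It gives
\[
\|F(J^r\gamma+z)\|=\|F_1(J^r(x,y)+z')\|=\|F_1[x,y]\|\ge1,
\]
where the inequality holds because some $\partial^\alpha F_1$ is a nonzero constant. The inequality is strict if $F_1$ involves the variables corresponding to $x$. If $F\in R_0$ and $F_1$ does not involve them, then $F$ is invariant under translation by the algebraic $\phi$-submodule $\Pi'(\bG_a^{g-g_2}\times0)$. This proves (b).

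\smallskip
\noindent{\bf\emph{Case 2.}} $\|\gamma\|\le1$. Since $H=\sum_{w\in S}\log^+|\gamma|_w$, Case 1 applies at some place of $S$. So $\gamma$ is free, and Proposition~\ref{Thue}(a) gives $\|F[\gamma]\|\ge1$. As $\|J^r\gamma\|\le1$, we also have $\|F(J^r\gamma+z)-F[\gamma]\|<1$.
\end{proof}

We can now prove the results stated in Section~\ref{notation}.

\begin{proof}[Proof of Theorems~\ref{abc} and \ref{differential}.]
A failure of any of the assertions produces a generic point at which it fails. For (iii) we choose the $i$-th term of the sequence so that $h(F(\gamma))<h(\gamma)/i$. So let $\gamma$ be generic. It is free by Proposition~\ref{key}(a), which proves Theorem~\ref{differential} and the nonvanishing in Theorem~\ref{abc}. Part (iii) follows from Proposition~\ref{key}(b), applied at a place where $\|\gamma\|>1$.

Let $F,G\in R$ be nonzero and coprime. We claim that
\begin{equation}\label{gcd}
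h_{\gcd}(F[\gamma],G[\gamma])=o(H).
\end{equation}
The places in $S$ contribute $o(H)$ by Proposition~\ref{key}(a). With $k$ as in Proposition~\ref{Thue}(b) and $\Sigma$ as in Proposition~\ref{common}, the other places contribute at most $k\sum_{v\in\Sigma}\deg v+o(H)=o(H)$. This proves \eqref{gcd}, and hence (ii).

For (i), let $F_1\in K[X]$ be irreducible, normalized so that one coefficient equals $1$. We have
\[
D^1F_1=F_1^{D}+\sum_i\frac{\partial F_1}{\partial X_i}X_i^{(1)},
\]
where $F_1^D$ is obtained by differentiating the coefficients. If $F_1$ divided $D^1F_1$, then all $\partial F_1/\partial X_i$ and $F_1^D$ would vanish, and $F_1$ would be a $p$-th power. It follows that a squarefree $F\in K[X]$ is coprime to $D^1F$. By \eqref{gcd} and Fact~\ref{Hasse}(b),
\begin{equation}\label{squarefree}
\sum_{v\notin S}\max(\ord_vF(\gamma)-1,0)\deg v=o(H).
\end{equation}
By the product formula, $h(F(\gamma))=\sum_v\log^+|F(\gamma)|_v^{-1}$. The places in $S$ contribute $o(H)$ to this sum, so \eqref{squarefree} gives $h(F(\gamma))=N_S^{(1)}(F(\gamma))+o(H)$.
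\end{proof}

\begin{proof}[Proof of Theorem~\ref{Vojta}.]
Suppose the counterexamples are Zariski dense. Then some sequence of them eventually leaves every proper closed subset, and so defines a point $P\in Y(\sK)$ for which evaluation embeds $K(Y)$ in $\sK$. The point $\gamma=(f_i(P))_i\in\sG^g$ is generic, and $H=O(h_B(P))$. The elements of $K(Y)$ are algebraic over $K(\gamma)$, so they have height $O(H)$. It suffices to show that
\[
h_{K_Y+\Delta}(P)\le N_S^{(1)}(\Delta,P)+o(H).
\]

Since $\gamma$ is free, the elements $1,D^1\gamma_1,\dots,D^1\gamma_g$ are linearly independent over $K(Y)$. Applying the derivation $D^1$ to a linear relation, we see that $dt,df_1,\dots,df_g$ are independent in $\Omega_{K(Y)/\Fp}$. They therefore form a basis, and $K(Y)$ is separable over $K(f_1,\dots,f_g)$. For $u\in K(Y)$ write $du=\partial_0u\,dt+\sum_i\partial_iu\,df_i$, so that
\[
D^1u=\partial_0u+\sum_{i=1}^g\partial_iu\cdot D^1\gamma_i.
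\]
The form $\omega=df_1\wedge\dots\wedge df_g$ is a nonzero rational section of $\Omega^g_{Y/K}(\Delta)$. Let $\lambda_v$ be the local heights for its divisor. They are given by $\log|\eta/\omega|_v$, where $\eta$ is a local generator, and $h_{K_Y+\Delta}(P)=\sum_v\lambda_v(P)+O(1)$.

\smallskip
\noindent{\bf\emph{A fixed place.}} We show that $\lambda_v(P)\le o(H)$ for every $v$. First,
\begin{equation}\label{partials}
\|\partial_iu\|\le\|u\|\qquad(u\in K(Y),\ 1\le i\le g).
\end{equation}
Otherwise $\|\partial_iu\|>\|D^1u\|$ by \eqref{bounded}. The affine form $\partial_0u+\sum_j\partial_ju\cdot X_j^{(1)}$ then vanishes at a point at distance less than $1$ from $D^1\gamma$. Take its norm from $K(Y)$ to $K(\gamma)$ and clear denominators. The result is a nonzero element of $R_1$ that contradicts Proposition~\ref{key}(a).

The compact space $Y(K_v)$ is a finite union of compact sets, each contained in a chart with \'etale coordinates $u_1,\dots,u_g$ in which $\Delta$ is given by $u_1\cdots u_s=0$. The point $P$ lies in one of these sets. There $\|u_i\|\le1$ and
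\[
\lambda_v(P)=\log\left|\frac{\det(\partial_ju_i)_{1\le i,j\le g}}{u_1\cdots u_s}\right|_v+O(1).
\]
This is at most $o(H)$ by \eqref{partials}. In particular we are free to enlarge $S$.

\smallskip
\noindent{\bf\emph{The places outside $S$.}} We may assume that $Y$ has a smooth projective model $\cY$ over $\cO_S$, on which $\Delta$ extends to a relative normal crossings divisor $\cD$. Let $\cY'$ be the normalization of the closure of the graph of $(f_1,\dots,f_g)$ in $\cY\times_{\cO_S}\bA^g_{\cO_S}$. The projection $\nu:\cY'\to\bA^g_{\cO_S}$ is proper and generically \'etale, so $P$ extends to an $\cO_S$-point of $\cY'$. Let $\mathcal U\subset\cY'$ be the \'etale locus of $\nu$, and let $\cD'$ be the preimage of $\cD$. Choose $F\in\cO_S[X]$, squarefree over $K$, which vanishes on the images of $\cD'$ and of $\cY'\setminus\mathcal U$.

Let $\mathcal C$ be the pullback to $\cY'$ of the divisor of $\omega$ as a section of $\Omega^g_{\cY/\cO_S}(\cD)$. It computes $\lambda_v$ for $v\notin S$. On $\mathcal U$ the form $\omega$ generates the relative $g$-forms. The pullback of a local generator $\eta$ is regular off $\cD'$, and has at most simple poles along $\cD'$, being a regular multiple of a wedge product of regular forms and forms $du/u$. Thus $\mathcal C\le\dv F$ on $\mathcal U$, and $\mathcal C\le0$ on $\mathcal U\setminus\cD'$. It follows that $\mathcal C\le c\dv F$ on all of $\cY'$, for some integer $c\ge1$.

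Let $\Sigma$ be the set of $v\notin S$ at which $P$ reduces to a point outside $\mathcal U$. Put $n_v=\max(\ord_vF(\gamma)-1,0)$. For $v\in\Sigma$ we have $\lambda_v(P)\le c(1+n_v)\deg v$. For the other $v\notin S$ we have $\lambda_v(P)\le(1+n_v)\deg v$ if $P$ meets $\cD$ at $v$, and $\lambda_v(P)\le0$ if it does not. By \eqref{squarefree},
\[
\sum_{v\notin S}\lambda_v(P)\le N_S^{(1)}(\Delta,P)+c\sum_{v\in\Sigma}\deg v+o(H).
\]

It remains to show that $\sum_{v\in\Sigma}\deg v=o(H)$. Regard $\cY'$ and $\bA^g_{\cO_S}$ as varieties of dimension $g+1$ over $\Fp$. The tangent vectors to $\bA^g_{\cO_S}$ with $dt=1$ form the variety $\operatorname{Spec}\cO_S[X,X^{(1)}]$, of dimension $2g+1$. Let $\mathcal Z$ be the closure of the set of such vectors that are images of tangent vectors to $\cY'$ at points outside $\mathcal U$. For $v\in\Sigma$, the reduction of $J^1\gamma$ is the image of the tangent vector to the section $P$, so it lies in $\mathcal Z$.

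The singular points of $\cY'$ form a set of dimension at most $g-1$, and each contributes to $\mathcal Z$ a set of dimension at most $g$. The smooth points outside $\mathcal U$ form a set of dimension at most $g$. At each of them $d\nu$ has rank at most $g$, so each contributes a set of dimension at most $g-1$. Hence $\mathcal Z$ has codimension at least $2$. Away from finitely many places, it therefore lies in the common zero set of two coprime elements of $R_1$. Proposition~\ref{common} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{ML}.]
Let $W$ be an irreducible component of the closure of $V\cap\Gamma^g$. Choose $\gamma\in\sG^g$ in $W$ and in no proper closed subset of $W$. The $\pi\in E^g$ with $\pi(\gamma)\in\bK$ form an $E$-submodule, say of rank $g-s$. The intersection of their kernels is an algebraic $\phi$-submodule of dimension $s$, and $W$ lies in a translate of it. On the other hand, some $s$ coordinates of $\gamma$ form a generic point of $\sG^s$, so they are algebraically independent by Proposition~\ref{key}. Thus $\dim W=s$, and $W$ is a translate of the identity component of this submodule.
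\end{proof}

\begin{proof}[Proof of Corollary~\ref{Siegel}.]
After enlarging $S$, the condition says that $\gamma-\alpha$ is an $S$-unit. If $K$ is separable over $\Fp(t)$, the corollary is Theorem~\ref{abc}(i) for $F=X-\alpha$.

In general let $e>1$ be the inseparable degree. Then $t=\theta^e$ for some $\theta\in K$ such that $K/\Fp(\theta)$ is separable. We use the Hasse derivatives with respect to $\theta$, and we let $S$ contain the places ramified over $\Fp(\theta)$. Fact~\ref{Hasse} (with $\theta$ in place of $t$), Fact~\ref{Zywina}, and the estimates \eqref{height} and \eqref{bounded} remain valid.

The proof of Lemma~\ref{linear} used separability only to find an element of $\cI$ whose linear part is a nonzero form of order $0$. For $g=1$, such an element still exists if $\cI$ contains a nonzero polynomial in $X$ and $X^{(e)}$ alone, because $T-t$ sends $X^{(e)}$ to $X$ on linear parts. So Steps 1--3 of Lemma~\ref{local}, with $g_1=1$ and $g_2=0$, apply to polynomials in these two variables. They show that $P(x,D^ex)\ne0$ for every nonzero $P\in K[X,X^{(e)}]$ and every $x\in\sG\setminus\Gamma$.

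Now suppose that $\gamma\in\sG\setminus\Gamma$ and that $\gamma-\alpha$ is an $S$-unit. By \eqref{triangular}, the quotient of $R_e$ by the ideal generated by the $D^j(\phi_{t^n}(X)+c_n-\alpha)$, $j\le e$, has dimension $N$ over $K$. So this ideal contains a nonzero $P\in K[X,X^{(e)}]$ of degree at most $2\sqrt N$. We have just seen that $P[\delta_n]\neq0$. Using this $P$ in \eqref{aux}, the proof of Proposition~\ref{Thue}(a) shows that $\|\gamma-\alpha\|\ge1$ at each place where $\|\gamma\|\le1$. At the remaining places of $S$, of which there is at least one, $\|\gamma-\alpha\|=\|\gamma\|>1$. This contradicts the product formula.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCZ} Y.~Bugeaud, P.~Corvaja and U.~Zannier, \emph{An upper bound for the G.C.D. of $a^n-1$ and $b^n-1$}, Math. Z. \textbf{243} (2003), 79--84.

\bibitem{CG} S.~Coccia and D.~Ghioca, \emph{A variant of Siegel's theorem for Drinfeld modules}, arXiv:2303.00118.

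\bibitem{Denis} L.~Denis, \emph{G\'eom\'etrie diophantienne sur les modules de Drinfel'd}, The arithmetic of function fields (Columbus, OH, 1991), de Gruyter, Berlin, 1992, 285--302.

\bibitem{Faltings} G.~Faltings, \emph{Diophantine approximation on abelian varieties}, Ann. of Math. (2) \textbf{133} (1991), 549--576.

\bibitem{Gao} G.~Gao, \emph{GCD and ABC inequalities for abelian varieties over function fields}, arXiv:2610.20379.

\bibitem{IMRN} D.~Ghioca, \emph{The Mordell--Lang theorem for Drinfeld modules}, Int. Math. Res. Not. (2005), no.~53, 3273--3307.

\bibitem{Ih} D.~Ghioca, \emph{Integral points for Drinfeld modules}, J. Number Theory \textbf{140} (2014).

\bibitem{GT} D.~Ghioca and T.~J.~Tucker, \emph{Siegel's theorem for Drinfeld modules}, Math. Ann. \textbf{339} (2007), 37--60.

\bibitem{findrin} D.~Ghioca and T.~J.~Tucker, \emph{Equidistribution and integral points for Drinfeld modules}, Trans. Amer. Math. Soc. \textbf{360} (2008).

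\bibitem{dynml} D.~Ghioca and T.~J.~Tucker, \emph{A dynamical version of the Mordell--Lang conjecture for the additive group}, Compos. Math. \textbf{144} (2008).

\bibitem{Goss} D.~Goss, \emph{Basic structures of function field arithmetic}, Springer-Verlag, Berlin, 1996.

\bibitem{Kaplansky} I.~Kaplansky, \emph{Maximal fields with valuations}, Duke Math. J. \textbf{9} (1942), 303--321.

\bibitem{NWY} J.~Noguchi, J.~Winkelmann and K.~Yamanoi, \emph{The second main theorem for holomorphic curves into semi-abelian varieties II}, Forum Math. \textbf{20} (2008), 469--503.

\bibitem{OpenAI} OpenAI, \emph{Vojta's conjecture and strong Bombieri--Lang}, preprint, December 2026.

\bibitem{Osgood} C.~F.~Osgood, \emph{Effective bounds on the ``diophantine approximation'' of algebraic functions over fields of arbitrary characteristic and applications to differential equations}, Indag. Math. \textbf{37} (1975), 105--119.

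\bibitem{Scanlon} T.~Scanlon, \emph{Diophantine geometry of the torsion of a Drinfeld module}, J. Number Theory \textbf{97} (2002), 10--25.

\bibitem{Siegel} C.~L.~Siegel, \emph{\"Uber einige Anwendungen diophantischer Approximationen}, Abh. Preuss. Akad. Wiss. Phys.-Math. Kl. (1929), no.~1.

\bibitem{Vojta} P.~Vojta, \emph{A more general $abc$ conjecture}, Int. Math. Res. Not. (1998), no.~21, 1103--1116.

\bibitem{Voloch} J.~F.~Voloch, \emph{Diophantine approximation in positive characteristic}, Period. Math. Hungar. \textbf{19} (1988), 217--225.

\bibitem{Yam04} K.~Yamanoi, \emph{Holomorphic curves in abelian varieties and intersections with higher codimensional subvarieties}, Forum Math. \textbf{16} (2004), 749--788.

\bibitem{Yam15} K.~Yamanoi, \emph{Holomorphic curves in algebraic varieties of maximal Albanese dimension}, Internat. J. Math. \textbf{26} (2015).

\bibitem{Yu} J.-K.~Yu, \emph{A Sato--Tate law for Drinfeld modules}, Compositio Math. \textbf{138} (2003), 189--197.

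\bibitem{Zywina} D.~Zywina, \emph{The Sato--Tate law for Drinfeld modules}, Trans. Amer. Math. Soc. \textbf{368} (2016); arXiv:1110.4098.

\end{thebibliography}

\end{document}
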